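# Hyperbolic metrics minimize the $L^{n/2}$ norm of Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed hyperbolic manifold of dimension $n\ge4$, the hyperbolic metric minimizes $\int|\mathrm{Ric}|^{n/2}$, $\int|\mathrm{Rm}|^{n/2}$ and $\int(\mathrm{Ric}_-)^{n/2}$ among all Riemannian metrics, uniquely up to scaling and isometry. We deduce this from a sharp inequality for maps of nonzero degree. We also prove, with an explicit constant, Gromov's conjecture that $\int(\mathrm{Ric}_-)^{n/2}$ bounds the simplicial volume of every closed manifold. There is no diameter, smallness or noncollapsing hypothesis.

## 1. Introduction

Throughout, $(M,g)$ is a closed, connected, oriented Riemannian $n$-manifold, and $\|M\|$ is its simplicial volume. Put
$$\rho(x)=\max\{0,\,-\text{(smallest eigenvalue of }\mathrm{Ric}_x)\}.$$
Tensor norms are Hilbert–Schmidt norms, and $T^\circ$ is the trace-free part of a symmetric 2-tensor $T$.

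**Theorem A.** *Let $n\ge4$, let $(X,g_0)$ be a closed oriented hyperbolic $n$-manifold, and let $f:M\to X$ have degree $d\neq0$. For every continuous symmetric 2-tensor $T$ with $\mathrm{Ric}\ge -T$,*
$$\int_M\Big((\operatorname{tr}T)^2+\frac{n-1}{2}|T^\circ|^2\Big)^{n/4}\ \ge\ |d|\,\big(n(n-1)\big)^{n/2}\operatorname{Vol}(X).$$
*In particular,*
$$\int_M\Big(\mathrm{Scal}^2+\frac{n-1}{2}|\mathrm{Ric}^\circ|^2\Big)^{n/4}\ \ge\ |d|\int_X|\mathrm{Scal}_{g_0}|^{n/2}.\tag{1}$$

**Corollary B.** *In the same setting, let $\mathcal K$ be any one of $\rho$, $|\mathrm{Ric}|$, $|\mathrm{Rm}|$. Then*
$$\int_M\mathcal K_g^{\,n/2}\ \ge\ |d|\int_X\mathcal K_{g_0}^{\,n/2}.$$
*Equality holds if and only if, after multiplying $g$ by a constant, $f$ is homotopic to a Riemannian covering.*

**Theorem C.** *For every $(M,g)$ of dimension $n\ge 3$,*
$$\|M\|\ \le\ n!\,\Big(\frac{n-1}{n}\Big)^{n/2}\int_M\rho^{n/2}.$$

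### Previous results

*Pointwise bounds.* Under $\mathrm{Ric}\ge-(n-1)g$, Gromov [Gr] proved $\|M\|\le C_n\operatorname{Vol}(M)$. Under the same hypothesis, Besson, Courtois and Gallot [BCG2] proved the sharp inequality $\operatorname{Vol}(M)\ge|d|\operatorname{Vol}(X)$.

*Exponents $p>n/2$.* Let $\bar k_p$ be the volume-normalized $L^p$ norm of $(\rho-(n-1))_+$. Following Gallot [Ga], Aubry [A] bounded $\|M\|$ when $\bar k_p$ is small in terms of the diameter. Under the same hypothesis, Chen and Wei [CW] bounded the volume entropy by $n-1+c\,\bar k_p^{1/2}$ and deduced an almost sharp volume inequality. Their constant $c$ depends on $n$, $p$ and the diameter.

*The critical exponent.* Aubry [A, §1] records as an open conjecture of Gromov that $\|M\|$ is bounded in terms of $\int\rho^{n/2}$. He also notes that the entropy estimate is false at this exponent. Leung [L] asked whether $\int|\mathrm{Ric}|^{n/2}$ has a positive lower bound on a manifold admitting negative curvature. For even-dimensional hyperbolic manifolds he obtained one among conformally flat metrics.

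For $n\ge4$, the hyperbolic metric was known to minimize $\int|\mathrm{Scal}|^{n/2}$ in its conformal class and among nearby metrics [BCG1]. See [M] for local results on $\int|\mathrm{Rm}|^p$. For $n=4$ it minimizes $\int|\mathrm{Rm}|^2$ by Gauss–Bonnet. For $n=3$, stronger scalar curvature inequalities follow from Perelman's work [KL, §93].

*Scalar curvature.* Schoen's conjecture [S] amounts to (1), for $M=X$, without the $\mathrm{Ric}^\circ$ term. Gromov also conjectured $\|M\|\le C_n\int(\mathrm{Scal}_-)^{n/2}$; see [MY] for recent vanishing results and [SK] for Kähler surfaces. That inequality would give Theorem C with some constant, but would not give the sharp statements above. We do not prove either scalar curvature conjecture.

### What is new

Theorem A and Corollary B are global and sharp in every dimension $n\ge4$. Theorem C proves the conjecture recorded in [A]. It also answers Leung's question, since negatively curved manifolds have positive simplicial volume [Gr].

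By the inequalities of Minkowski and Hölder, Corollary B gives
$$|d|\operatorname{Vol}(X)\le\Big(1+\frac{\bar k_p}{n-1}\Big)^{n/2}\operatorname{Vol}(M)\qquad\text{for all }p\ge n/2 .$$
This removes the diameter and smallness assumptions from the volume inequality in [CW], and includes the endpoint $p=n/2$.

### Method

Our argument parallels that of Chen and Wei. They bound a logarithmic growth rate on the universal cover by an *averaged* error, with no loss in the leading constant. The quadratic term of the Riccati equation absorbs the curvature in $L^p$, as in [PW]. The result is then fed into the inequality of [BCG2].

Their restriction $p>n/2$ comes from the pole of the distance function. The diameter enters when averages over balls are compared with averages over $M$. We work instead with the logarithm of a positive harmonic function, which has no pole. We average against harmonic measure, so that all averages descend exactly to $M$. Identity (5) below replaces the Riccati equation, and a Fisher information $I$ replaces the growth rate.

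For the Poisson boundary, the mean of $I$ is Kaimanovich's entropy [K], which X. Wang [W] studied under pointwise Ricci bounds. Heat-kernel Fisher metrics were recently used for volume growth in [Ge]. The passage from $I$ to topology uses the barycenter method [DE, BCG2] and Gromov's smoothing [Gr]. The new estimates are Propositions 3 and 4.

From now on $n\ge3$ and $m=n-1$.

## 2. Equivariant harmonic measures

Let $\Gamma=\pi_1(M)$ act on the universal cover $\tilde M$, and fix $o\in\tilde M$. Let $\mathcal H$ be the set of positive harmonic functions $u$ on $\tilde M$ with $u(o)=1$. By the Harnack inequality and elliptic estimates, $\mathcal H$ is compact in $C^\infty_{\rm loc}$, and its elements are locally uniformly bounded away from zero. This justifies all differentiations under the integral sign below.

Fix $0\le\chi\in C_c^\infty(\tilde M)$ whose translates $\chi_\gamma(x)=\chi(\gamma^{-1}x)$ sum to $1$. The following construction is standard in spirit.

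**Lemma 1.** *Let $\Gamma$ act by homeomorphisms on a nonempty compact Hausdorff space $Z$. There are a Radon probability measure $\nu$ on $Z$ and a Borel map $Z\ni\xi\mapsto u_\xi\in\mathcal H$ such that the measures $d\nu_x(\xi)=u_\xi(x)\,d\nu(\xi)$ are probability measures and satisfy $\nu_{\gamma x}=\gamma_*\nu_x$.*

*Proof.* Fix $z\in Z$. For $\varphi\in C(Z)$ put
$$S\varphi=\sum_\gamma\varphi(\gamma z)\chi_\gamma,\qquad S_j\varphi=\frac1j\int_0^je^{t\Delta}S\varphi\,dt .$$
The operators $S_j$ are positive and $\Gamma$-equivariant. They satisfy $S_j1=1$, because $\tilde M$ has bounded curvature and is therefore stochastically complete. Moreover
$$|S_j\varphi|\le\|\varphi\|_\infty,\qquad|\Delta S_j\varphi|\le2\|\varphi\|_\infty/j.$$
By interior estimates, $S_j\varphi$ converges locally uniformly along a fixed free ultrafilter, and the limit is harmonic. By the Riesz theorem the limit is $\int\varphi\,d\nu_x$, for an equivariant family of Radon probability measures $\nu_x$.

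Put $\nu=\nu_o$. The Harnack inequality gives $\nu_x\le C\nu$, locally uniformly in $x$. Approximating indicator functions in $L^1(\nu)$ by continuous functions, we see that $x\mapsto\nu_x(U)$ is harmonic for every Borel set $U$.

Choose a dense sequence $x_i\in\tilde M$ and Borel densities $d\nu_{x_i}/d\nu$. Choose successively finer finite Borel partitions $\mathcal P_l$ of $Z$ which generate a $\sigma$-algebra making all these densities measurable. If $\xi\in U\in\mathcal P_l$ and $\nu(U)>0$, put $u^l_\xi(x)=\nu_x(U)/\nu(U)$. Then $u^l_\xi\in\mathcal H$.

By martingale convergence, for almost every $\xi$ we have $u^l_\xi(x_i)\to(d\nu_{x_i}/d\nu)(\xi)$ for all $i$. By compactness of $\mathcal H$, the functions $u_\xi^l$ then converge to some $u_\xi\in\mathcal H$. Put $u_\xi=1$ on the exceptional null set. The identity $\nu_x(U)=\int_Uu_\xi(x)\,d\nu$ holds at each $x_i$, and hence everywhere by continuity. ∎

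Fix such a family, and put $\alpha_\xi=\nabla\log u_\xi$. Equivariance gives $u_{\gamma\xi}(\gamma x)=u_{\gamma\xi}(\gamma o)\,u_\xi(x)$ for almost every $\xi$ and all $x,\gamma$. Hence $\gamma_*\alpha_\xi=\alpha_{\gamma\xi}$.

For a tensor $V_\xi$ built from $g$, $\alpha_\xi$ and its covariant derivatives, write
$$\mathbb E[V](x)=\int_ZV_\xi(x)\,u_\xi(x)\,d\nu(\xi).$$
This tensor is $\Gamma$-invariant, so it descends to $M$. We now drop the index $\xi$.

For a vector field $V$, put $\operatorname{div}_uV=\operatorname{div}V+\langle\alpha,V\rangle$. Then
$$\operatorname{div}\mathbb E[V]=\mathbb E[\operatorname{div}_uV],\qquad\text{and so}\qquad\int_M\mathbb E[\operatorname{div}_uV]=0.\tag{2}$$
Define the Fisher tensor and its trace by
$$H=\mathbb E[\alpha\otimes\alpha]\ge0,\qquad I=\operatorname{tr}H=\mathbb E|\alpha|^2 .$$
Differentiating $\int u_\xi\,d\nu=1$ once and twice gives
$$\mathbb E[\alpha]=0,\qquad\mathbb E[\nabla\alpha]=-H.\tag{3}$$

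## 3. Sharp integral estimates for $I$

For a positive harmonic function $u$, put
$$\alpha=\nabla\log u,\qquad y=|\alpha|^2,\qquad A=\nabla\alpha,\qquad B=A+\frac{y\,g-\alpha\otimes\alpha}{m}.$$
Harmonicity says $\operatorname{tr}A=-y$. Therefore
$$\operatorname{div}_u\alpha=0,\qquad\operatorname{tr}B=0,\qquad B\alpha=A\alpha=\tfrac12\nabla y.\tag{4}$$
For the Poisson kernel of $\mathbb H^n$ one has $B=0$ and $y=m^2$.

**Lemma 2.** *With $b=\frac{n-3}{2m}$,*
$$\operatorname{div}_u\big(B\alpha+b\,y\,\alpha\big)=|B|^2+\frac{y^2}{m}+\mathrm{Ric}(\alpha,\alpha).\tag{5}$$

*Proof.* Bochner's formula for $\log u$ gives
$$\tfrac12\Delta y=|A|^2-2B(\alpha,\alpha)+\mathrm{Ric}(\alpha,\alpha).$$
Since $\operatorname{tr}B=0$ and $|yg-\alpha\otimes\alpha|^2=my^2$,
$$|A|^2=|B|^2+\frac2mB(\alpha,\alpha)+\frac{y^2}m .$$
Hence
$$\operatorname{div}_u(B\alpha)=\tfrac12\Delta y+B(\alpha,\alpha)=|B|^2+\frac{y^2}m+\mathrm{Ric}(\alpha,\alpha)-\Big(1-\frac2m\Big)B(\alpha,\alpha).$$
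By (4), $\operatorname{div}_u(y\alpha)=2B(\alpha,\alpha)$. Since $2b=1-2/m$, the lemma follows. ∎

**Proposition 3.** *For every $p\ge3/2$,*
$$\int_MI^p\le m^p\int_M\rho^p .$$

*Proof.* For $\varepsilon>0$ let $w(y)=(y+\varepsilon)^{p-2}$, and let $W$ be a primitive of $w$. By (4) and (5),
$$\operatorname{div}_u\big(w(y)B\alpha+bW(y)\alpha\big)=w\Big(|B|^2+\frac{y^2}m+\mathrm{Ric}(\alpha,\alpha)\Big)+2w'|B\alpha|^2 .$$
We have $w|B|^2+2w'|B\alpha|^2\ge0$. This is clear for $p\ge2$. For $3/2\le p<2$ it follows from $|B\alpha|^2\le y|B|^2$ and $2y|w'|\le w$.

Thus (2) and $\mathrm{Ric}(\alpha,\alpha)\ge-\rho y$ give
$$\int_M\mathbb E[w(y)y^2]\le m\int_M\rho\,\mathbb E[w(y)y].$$
Let $\varepsilon\to0$, using that $y$ is uniformly bounded over a fundamental domain. Hölder's inequality then gives
$$\int_M\mathbb E[y^p]\le m\int_M\rho\,\mathbb E[y^{p-1}]\le m\Big(\int_M\rho^p\Big)^{1/p}\Big(\int_M\mathbb E[y^p]\Big)^{1-1/p}.$$
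Finally, $I^p\le\mathbb E[y^p]$ by Jensen's inequality. ∎

That proof discards $|B|^2$. To reach the Hilbert–Schmidt norm of $\mathrm{Ric}$ we keep this term, and split it into a mean and a variance. The mean controls $H^\circ$, and the variance absorbs the error caused by a weight.

Write $Q(T)=(\operatorname{tr}T)^2+\frac m2|T^\circ|^2$.

**Proposition 4.** *If $n\ge4$ and $\mathrm{Ric}\ge-T$, with $T$ continuous, then*
$$\int_MI^{n/2}\le\Big(\frac mn\Big)^{n/2}\int_MQ(T)^{n/4}.$$

*Proof.* **Step 1: averaging.** Put $P=\mathbb E[B\alpha]$ and $D=\mathbb E\,|B-\mathbb EB|^2$. By (3),
$$\mathbb EB=-H+\frac{Ig-H}{m}=-\frac nmH^\circ,\qquad\text{so}\qquad\mathbb E|B|^2=D+\frac{n^2}{m^2}|H^\circ|^2 .$$
Since $\mathbb E\alpha=0$, we have $P=\mathbb E[(B-\mathbb EB)\alpha]$. By Cauchy–Schwarz,
$$|P|^2\le D\,I.\tag{6}$$
Differentiating $I=\int y\,u\,d\nu$ gives $\nabla I=\mathbb E[y\alpha]+2P$. Therefore
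$$\mathbb E[B\alpha+by\alpha]=b\nabla I+(1-2b)P=b\nabla I+\frac2mP.$$
Average (5) and use $\mathbb E[y^2]\ge I^2$. We obtain, pointwise on $M$,
$$\operatorname{div}\Big(b\nabla I+\frac2mP\Big)\ \ge\ D+\frac{I^2}m+\frac{n^2}{m^2}|H^\circ|^2+\langle\mathrm{Ric},H\rangle.\tag{7}$$

**Step 2: weighting.** Let $q=(n-4)/2\ge0$. Multiply (7) by $(I+\varepsilon)^q$ and integrate by parts. The left side becomes
$$-q\int_M(I+\varepsilon)^{q-1}\Big(b|\nabla I|^2+\frac2m\langle P,\nabla I\rangle\Big).$$
Since $b>0$, we may complete the square and use (6). The expression is at most
$$\frac q{bm^2}\int_M(I+\varepsilon)^{q-1}|P|^2\ \le\ \frac{n-4}{(n-1)(n-3)}\int_M(I+\varepsilon)^qD .$$
The coefficient is less than $1$, so this is absorbed by the term $D$ in (7). Now let $\varepsilon\to0$, and use $H\ge0$ and $\mathrm{Ric}\ge-T$. With the convention $I^0=1$,
$$\int_MI^q\Big(\frac{I^2}m+\frac{n^2}{m^2}|H^\circ|^2\Big)\le\int_MI^q\,\langle T,H\rangle.\tag{8}$$

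**Step 3: absorption.** By Young's inequality,
$$\langle T,H\rangle=\frac{I\operatorname{tr}T}n+\langle T^\circ,H^\circ\rangle\le\frac{I^2}{2m}+\frac{m(\operatorname{tr}T)^2}{2n^2}+\frac{n^2}{m^2}|H^\circ|^2+\frac{m^2}{4n^2}|T^\circ|^2 .$$
Substituting in (8) gives
$$\int_MI^{n/2}\le\frac{m^2}{n^2}\int_MI^{(n-4)/2}\,Q(T).$$
For $n=4$ this is the claim. For $n>4$, apply Hölder's inequality with exponents $n/(n-4)$ and $n/4$. ∎

## 4. Maps to hyperbolic manifolds

For $\xi\in\partial\mathbb H^n$, let $\theta_\xi$ be the gradient of a Busemann function centered at $\xi$. Thus $|\theta_\xi|=1$ and $\nabla\theta_\xi=\mathrm{Id}-\theta_\xi\otimes\theta_\xi$. We use three results from [BCG2], valid for $n\ge3$.

**(F1)** (Appendix A; see also [DE].) For every nonatomic probability measure $\mu$ on $\partial\mathbb H^n$, there is a unique $z\in\mathbb H^n$ with $\int\theta_\xi(z)\,d\mu(\xi)=0$.

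**(F2)** (Appendix B.) A positive definite symmetric $n\times n$ matrix $K$ of trace $1$ satisfies
$$\frac{\det K}{\det(\mathrm{Id}-K)^2}\le\Big(\frac n{m^2}\Big)^n.$$

**(F3)** (The equality case of the main theorem, combined with Bishop's inequality.) Suppose $f:M\to X$ has degree $d\ne0$, $\mathrm{Ric}\ge-mg$, and $\operatorname{Vol}(M)=|d|\operatorname{Vol}(X)$. Then $f$ is homotopic to a Riemannian covering.

**Proposition 5.** *Let $f:M\to X$ have degree $d\neq0$. Let $\Gamma$ act on $Z=\partial\mathbb H^n$ through $f_*$, and take the family given by Lemma 1. Then*
$$|d|\operatorname{Vol}(X)\le m^{-n}\int_MI^{n/2}.$$

*Proof.* Since $d\ne0$, the group $f_*\Gamma$ has finite index in $\pi_1(X)$. It is thus a cocompact lattice, and has no finite orbit in $Z$.

We first show that the measures $\nu_x$ have no atoms. The functions $x\mapsto\nu_x(\{\xi\})$ are harmonic with values in $[0,1]$, hence equicontinuous. So $a(x)=\max_\xi\nu_x(\{\xi\})$ is continuous and $\Gamma$-invariant. It therefore attains its maximum $a_0=\nu_{x_0}(\{\xi_0\})$. By the maximum principle, $\nu_x(\{\xi_0\})=a_0$ for all $x$. Hence $\nu_o(\{\gamma^{-1}\xi_0\})=a_0$ for all $\gamma$. The orbit of $\xi_0$ is infinite, so $a_0=0$.

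By (F1) we may define an $f_*$-equivariant map $F:\tilde M\to\mathbb H^n$ by
$$\int_Z\theta_\xi(F(x))\,u_\xi(x)\,d\nu(\xi)=0.\tag{9}$$
With $\theta_\xi$ evaluated at $F(x)$, put
$$K=\int\theta_\xi\otimes\theta_\xi\,d\nu_x,\qquad L=\int\theta_\xi\otimes\alpha_\xi\,d\nu_x.$$
Then $K\ge0$ and $\operatorname{tr}K=1$. Also $\mathrm{Id}-K>0$, because $\nu_x$ is not supported on two points. By the implicit function theorem $F$ is smooth, and differentiating (9) gives
$$(\mathrm{Id}-K)\,dF=-L .$$

The matrix $\begin{pmatrix}K&L\\L^t&H\end{pmatrix}$ is a Gram matrix, so $(\det L)^2\le\det K\det H$. If $\det K=0$, then $\operatorname{Jac}F=0$. Otherwise (F2) and $\det H\le(I/n)^n$ give
$$|\operatorname{Jac}F|^2\le\frac{\det K\,\det H}{\det(\mathrm{Id}-K)^2}\le\Big(\frac I{m^2}\Big)^n .$$
The geodesic homotopy between $F$ and the equivariant lift of $f$ descends to $M$. So $F$ induces a map $M\to X$ of degree $d$, and $|d|\operatorname{Vol}(X)\le\int_M|\operatorname{Jac}F|$. ∎

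**Proof of Theorem A.** Propositions 5 and 4 give
$$|d|\operatorname{Vol}(X)\le(nm)^{-n/2}\int_MQ(T)^{n/4}.$$
Taking $T=-\mathrm{Ric}$ gives (1). ∎

**Proof of Corollary B.** *The inequalities.* For $T=\rho g$ we have $Q(T)=n^2\rho^2$, so Theorem A gives
$$\int_M\rho^{n/2}\ge|d|\,m^{n/2}\operatorname{Vol}(X).\tag{10}$$

Next, $n|\mathrm{Ric}|^2=Q(-\mathrm{Ric})+\frac{n+1}2|\mathrm{Ric}^\circ|^2$. Since $(s+t)^{n/4}\ge s^{n/4}+t^{n/4}$ for $s,t\ge0$, inequality (1) gives the stronger statement
$$\int_M|\mathrm{Ric}|^{n/2}\ \ge\ |d|\int_X|\mathrm{Ric}_{g_0}|^{n/2}+\Big(\frac{n+1}{2n}\Big)^{n/4}\int_M|\mathrm{Ric}^\circ|^{n/2}.\tag{11}$$

Finally, the orthogonal decomposition of the curvature tensor gives
$$|\mathrm{Rm}|^2\ge\frac4{n-2}|\mathrm{Ric}^\circ|^2+\frac2{nm}\mathrm{Scal}^2\ge\frac2m|\mathrm{Ric}|^2,$$
with equality for $g_0$. So the inequality for $|\mathrm{Rm}|$ follows from that for $|\mathrm{Ric}|$. Equality for $|\mathrm{Rm}|$ forces equality for $|\mathrm{Ric}|$.

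*Equality.* If equality holds for $|\mathrm{Ric}|$, then $g$ is Einstein by (11).

Suppose instead that equality holds in (10). Put $N=\mathrm{Ric}+\rho g\ge0$ and $T_s=\rho g-sN$. For $0\le s\le1$ we have $\mathrm{Ric}+T_s=(1-s)N\ge0$. By Theorem A, $\int_MQ(T_s)^{n/4}$ is minimal on $[0,1]$ at $s=0$. The function $Q^{n/4}$ is $C^1$, so
$$0\le\frac d{ds}\Big|_{s=0}\int_MQ(T_s)^{n/4}=-\frac n2\int_M(n\rho)^{n/2-1}\operatorname{tr}N .$$
Thus $\mathrm{Ric}=-\rho g$ on the nonempty open set $\{\rho>0\}$. By Schur's lemma, $\rho$ is locally constant there. A nonempty level set $\{\rho=c\}$ with $c>0$ is therefore open and closed. So $g$ is again Einstein.

In every case the Einstein constant is negative, by (10). Rescale so that $\mathrm{Ric}=-mg$. Equality now reads $\operatorname{Vol}(M)=|d|\operatorname{Vol}(X)$, and (F3) applies. The converse follows from the scale invariance of the three integrals. ∎

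## 5. Simplicial volume

We use two standard facts. Let $c:\Gamma^{n+1}\to\mathbb R$ be a $\Gamma$-invariant alternating cocycle. Write $\langle c,[M]\rangle$ for the evaluation on $[M]$ of its pullback under the classifying map.

**(G1)** Gromov's duality principle and mapping theorem [Gr] give
$$\|M\|=\sup\{\langle c,[M]\rangle:\|c\|_\infty\le1\}.$$

**(G2)** The pullback of $c$ is represented in de Rham cohomology by the invariant form
$$\omega_0=\sum c(\gamma_0,\dots,\gamma_n)\,\chi_{\gamma_0}\,d\chi_{\gamma_1}\wedge\dots\wedge d\chi_{\gamma_n}.$$
This is the Whitney form of $c$, pulled back by the equivariant map $x\mapsto(\chi_\gamma(x))_\gamma$ to the full simplex on $\Gamma$.

Apply Lemma 1 to the Stone–Čech compactification $Z=\beta\Gamma$, with the action induced by left translation. Signed Radon measures on $Z$ are the bounded linear functionals on $\ell^\infty(\Gamma)$.

**Proposition 6.** *For this family,*
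$$\|M\|\le n!\,n^{-n/2}\int_MI^{n/2}.$$

*Proof.* Let $c$ be a cocycle as above with $\|c\|_\infty\le1$. For $\mu_0,\dots,\mu_n\in\ell^\infty(\Gamma)^*$, define $\hat c(\mu_0,\dots,\mu_n)$ by applying $\mu_n$ to the last variable of $c$, then $\mu_{n-1}$ to the preceding one, and so on. The form $\hat c$ is multilinear and $\Gamma$-invariant, and
$$|\hat c(\mu_0,\dots,\mu_n)|\le\prod_i\|\mu_i\|.$$
Applying $n+2$ functionals in the same order to the cocycle identity gives
$$\sum_{i=0}^{n+1}(-1)^i\mu_i(1)\;\hat c(\mu_0,\dots,\mu_{i-1},\mu_{i+1},\dots,\mu_{n+1})=0.\tag{12}$$

On $\tilde M\times[0,1]$ define
$$\mu(x,s)=(1-s)\sum_\gamma\chi_\gamma(x)\delta_\gamma+s\,\nu_x .$$
This map is equivariant and has total mass $\mu(1)\equiv1$. It is smooth for the total variation norm, by the uniform local bounds on $\mathcal H$. Define an invariant $n$-form by
$$\omega(v_1,\dots,v_n)=\sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)\,\hat c\big(\mu,\partial_{v_{\sigma(1)}}\mu,\dots,\partial_{v_{\sigma(n)}}\mu\big).$$
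Its exterior derivative is an alternating sum of terms $\hat c(\partial_{v_0}\mu,\dots,\partial_{v_n}\mu)$. Derivatives of $\mu$ have total mass zero. Hence each of these terms vanishes, by (12) applied to $(\mu,\partial_{v_0}\mu,\dots,\partial_{v_n}\mu)$.

So $\omega$ descends to a closed form on $M\times[0,1]$. It restricts to $\omega_0$ at $s=0$. Let $\omega_1$ be its restriction at $s=1$. By (G2) and Stokes' theorem,
$$\langle c,[M]\rangle=\int_M\omega_1.$$

For an orthonormal basis $e_1,\dots,e_n$ at $x$,
$$\|\partial_{e_i}\nu_x\|=\int_Z|\langle\alpha,e_i\rangle|\,d\nu_x\le H(e_i,e_i)^{1/2}.$$
By the arithmetic–geometric mean inequality,
$$|\omega_1(e_1,\dots,e_n)|\le n!\prod_iH(e_i,e_i)^{1/2}\le n!\,(I/n)^{n/2}.$$
Integrate over $M$ and apply (G1). ∎

**Proof of Theorem C.** Combine Proposition 6 with Proposition 3 for $p=n/2\ge3/2$. ∎
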